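\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\ca{\mathsf{CA_0}}
\newcommand\dc{\mathsf{DC_0}}
\newcommand\aca{\mathsf{ACA_0}}
\newcommand\rca{\mathsf{RCA_0}}
\newcommand\id{\mathsf{id}}
\newcommand\res{{\upharpoonright}}
\newcommand\N{\mathbb{N}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ar}{ar}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\out}{out}
\numberwithin{equation}{section}

\begin{document}
\title{Functorial Fast-Growing Hierarchies of Higher Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

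\begin{abstract}
Aguilera, Pakhomov and Weiermann characterized $\Pi^1_1$-$\ca$ by the statement that the functorial binary fast-growing hierarchy preserves wellfoundedness. We define this hierarchy at every finite type. We show that the corresponding statement at type $n$ is equivalent, over $\rca$, to the statement that every set lies in a countable coded $\beta_n$-model. In particular, type $2$ gives a wellordering principle equivalent to $\Pi^1_2$-$\ca$.

By iterating the hierarchies, we obtain notation systems for the proof-theoretic ordinals of all the theories $\Pi^1_n$-$\ca$ and of full second-order arithmetic.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The \emph{binary fast-growing hierarchy} attached to a dilator $D$ consists of the functions $B_\alpha$, for $\alpha\in D(\omega)$, given by
\begin{equation}\label{eqB}
B_\alpha(m)=\sup\big(\{m+1\}\cup\{B_\beta B_\beta(m):\beta<\alpha,\ \beta\in D(m)\}\big).
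\end{equation}
Dropping the condition $\beta<\alpha$ gives a function $B_D$. Its values are finite if $D$ is \emph{weakly finite}, that is, if every $D(m)$ is finite. Aguilera, Pakhomov and Weiermann \cite{APW} showed that $B_D$ is a functor. They identified its extension to linear orders with a system of ordinal collapses, which makes sense for every $D$, and proved the following.

\begin{theorem}[Aguilera--Pakhomov--Weiermann]\label{ThmAPW}
Over $\aca$, each of the following statements is equivalent to $\Pi^1_1$-$\ca$:
\begin{enumerate}
\item $B_D$ is a weakly finite dilator whenever $D$ is;
\item $B_D$ is a dilator whenever $D$ is.
\end{enumerate}
\end{theorem}

They also remark that the base theory can be lowered to $\rca$. We shall show that Theorem \ref{ThmAPW} is the first case of a theorem about all finite types.

The objects of higher type are Girard's \emph{ptykes}. A $0$-ptyx is a wellorder. A $(k+1)$-ptyx is a functor from $k$-ptykes to wellorders which is given by a denotation system, so the $1$-ptykes are the dilators. We call a functor of this kind from $(n-1)$-ptykes to $(n-1)$-ptykes an \emph{$n$-operator}. Thus $1$-operators are again dilators, and $2$-operators map dilators to dilators. Precise definitions are in \S\ref{SectPrelim}.

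In \S\ref{SectHierarchy} we associate a functor $B_P$ of the same type to each $n$-operator $P$. It follows the recursion \eqref{eqB}, with the number $m$ replaced by a functor $E$. When $B_\alpha(E)$ is evaluated at an argument $X$, the condition $\beta\in D(m)$ becomes
\[\beta\in P\big(E(X+\cdot)\big)(X).\]
The shift $E(X+\cdot)$ is the new ingredient. It lets a collapsing term contain both parameters from $X$ and bound variables that range over whatever may be placed after $X$. For $n=1$ there is no argument $X$, and $B_P$ is the functor of \cite{APW}.

\begin{theorem}\label{MainIntro}
Let $n\geq1$. The following are equivalent over $\rca$:
\begin{enumerate}
\item strong $\Sigma^1_n$-$\dc$, that is, $\aca$ together with the statement that every set lies in a countable coded $\beta_n$-model;
\item for every weakly finite $n$-operator $P$, $B_P$ is a weakly finite $n$-operator;
\item for every $n$-operator $P$, $B_P$ is an $n$-operator;
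\item for every $n$-operator $P$, the linear order $B_P(0)(0)$ is a wellorder.
\end{enumerate}
\end{theorem}

One might hope to have $\Pi^1_n$-$\ca$ in the first item for all $n$. Combined with standard facts on choice principles (Theorem \ref{ThmSimpson}), the theorem shows exactly when this is possible.

\begin{corollary}\label{CorIntro}
For $n=1$ and $n=2$, statements (2)--(4) are equivalent to $\Pi^1_n$-$\ca$. For $n\geq3$, they imply $\Pi^1_n$-$\ca$ and have the same $\Pi^1_4$ consequences as that theory, but they are unprovable even in full second-order arithmetic.
\end{corollary}

Theorem \ref{MainIntro} is proved in \S\ref{SectTheorem}. The reversal rests on a lemma about collapsing trees, proved in \S\ref{SectTrees}. It uses no cut elimination, and for $n=1$ it gives a direct proof of Theorem \ref{ThmAPW}. The lemma can also be iterated. In \S\ref{SectOrdinals} we define functors $\Theta^n_j$ by starting from an elementary functor and repeatedly applying the operations $B$ of types $1,\dots,n$. Their values at the empty arguments are primitive recursive linear orders.

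\begin{theorem}\label{OrdIntro}
For every $n\geq1$, the proof-theoretic ordinal of $\Pi^1_n$-$\ca$ is the supremum of the order types of $\Theta^n_j(0,\dots,0)$ for $j\in\N$. Hence the proof-theoretic ordinal of full second-order arithmetic is the supremum over all $n$ and $j$.
\end{theorem}

Theorem \ref{MainIntro} belongs to the study of wellordering principles of higher type. Freund \cite{Fr19,Fr20} characterized $\Pi^1_1$-$\ca$ by Bachmann--Howard fixed points of dilators, and the reversal in \cite{APW} relies on his theorem. Freund and Rathjen \cite{FR} treated iterated $\Pi^1_1$-comprehension. Aguilera, Freund and Weiermann \cite{AFW} treated a version of Girard's functor $\Lambda$. At the next type, the closest result is Freund's characterization of $\Pi^1_2$-induction by fixed points of normal functors on dilators \cite{Fr21}, where $\Pi^1_2$-comprehension is named as a motivation. We know of no earlier collapsing principle equivalent to $\Pi^1_2$-$\ca$.

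Ordinal analyses at this strength, by other methods, are due to Rathjen \cite{Ra95} for $\Pi^1_2$-comprehension and to Arai \cite{Ar} for $\Pi_N$-collection. Towsner has proposed an analysis of second-order arithmetic, in which he anticipates a connection with ptykes \cite{To24}, as well as notations in which collapsing functions bind variables \cite{To25}. Our collapsing lemma is inspired by Buchholz's $\Omega$-rule \cite{Bu81} and by the description of $\Pi^1_1$-comprehension through leftmost paths \cite{Ma96}. The wellordering proof adapts that of \cite{APW}, and the reduction to weakly finite operators uses the padding idea of that paper.

\section{Preliminaries}\label{SectPrelim}
We present ptykes as denotation systems; see \cite{Gi81,GR85} for background. The \emph{levels} $k$ and $n$ are always standard numbers.

\begin{definition}
There is exactly one $(-1)$-preptyx. It is denoted by $0$ and has no symbols. Suppose that preptykes and their embeddings have been defined at each level in some finite list. Let $\vec X$ range over tuples of preptykes of these levels, treated componentwise. A \emph{system} $F$ with arguments $\vec X$ consists of:
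\begin{enumerate}
\item a set of \emph{symbols} $t\in\N$, each with an \emph{arity} $\ar(t)$, which is a tuple of finite preptykes from a fixed set of representatives of the isomorphism types;
\item \emph{comparison rules} which linearly order each of the sets
\[F(\vec X)=\{t(u): t\text{ is a symbol and }u\colon\ar(t)\to\vec X\text{ is an embedding}\}.\]
The comparison of $t(u)$ with $t'(u')$ may depend only on $t$, $t'$ and the isomorphism type of $(\rng u\cup\rng u',u,u')$.
\end{enumerate}
An \emph{embedding} of systems is an injection of symbols that preserves arities and comparison rules. Every set of symbols determines a \emph{substructure}, and a system is \emph{finite} if it has finitely many symbols. A \emph{$(k+1)$-preptyx} is a system with one argument, of level $k$.

A system is \emph{wellfounded} if it maps all tuples of ptykes to wellorders. A \emph{$k$-ptyx} is a wellfounded $k$-preptyx. The $(-1)$-preptyx counts as a finite ptyx.
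\end{definition}

So $0$-preptykes are linear orders, $1$-preptykes are predilators, and being a $k$-ptyx is a $\Pi^1_{k+1}$ property. By induction on the level, only finitely many isomorphism types occur in (2) for given $t,t'$. Hence finite preptykes are coded by numbers, and the basic operations on them are primitive recursive. Finite preptykes are rigid, because an automorphism of a finite $F$ acts trivially on each finite order $F(\ar t)$.

We call $t$ the \emph{head} of $t(u)$ and $\supp(t(u))=\rng u$ its \emph{support}. An embedding $f$ of arguments acts by $F(f)(t(u))=t(f\circ u)$. Conversely, suppose a functor into linear orders has finite supports which commute with embeddings, and that $\sigma\in\rng F(f)$ whenever $\supp(\sigma)\subseteq\rng f$. Then it is a system, whose symbols are the elements with full support over the finite representatives. Embeddings of systems correspond to natural families of strictly increasing maps that preserve supports. We usually describe systems and embeddings in this way.

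\begin{definition}
An \emph{$n$-preoperator} is a system $P(E,X)$ with $E$ of level $n-1$ and $X$ of level $n-2$. We write $P(E)$ for the $(n-1)$-preptyx $P(E,\cdot)$. An \emph{$n$-operator} is a wellfounded $n$-preoperator.

A ptyx $E$ is \emph{weakly finite} if $E(Z)$ is finite for every finite ptyx $Z$. An operator is \emph{weakly finite} if it maps weakly finite ptykes to weakly finite ptykes.
\end{definition}

Strong $\Sigma^1_n$-$\dc$ is $\aca$ together with the scheme
\begin{equation}\label{eqDC}
\exists Z\,\forall i\,\forall Y\,\big(\eta(i,(Z)^i,Y)\to\eta(i,(Z)^i,(Z)_i)\big)
\end{equation}
for $\Sigma^1_n$ formulas $\eta$, where $(Z)^i$ is the join of the sets $(Z)_l$ with $l<i$. A \emph{$\beta_n$-model} is an $\omega$-model for which $\Sigma^1_n$ formulas with parameters from the model are absolute. We use the following facts; see \cite[\S VII.6 and \S VII.7]{Si}, in particular Theorems VII.6.9, VII.6.20 and VII.7.4.

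\begin{theorem}\label{ThmSimpson}
Over $\aca$, strong $\Sigma^1_n$-$\dc$ is equivalent to the statement that every set lies in a countable coded $\beta_n$-model. It implies $\Pi^1_n$-$\ca$ and is $\Pi^1_4$-conservative over it. For $n\leq2$ the two theories coincide. For $n\geq3$ it implies $\Sigma^1_3$ choice, which is unprovable in full second-order arithmetic (Feferman--L\'evy).
\end{theorem}

\subsection{Conventions}
If $X\subseteq Y$, we regard $F(X)$ as a suborder of $F(Y)$. A linear order is identified with a constant system, and $0$ denotes the empty one. Sums and products of systems are taken pointwise. Products are ordered lexicographically, with the first coordinate dominant. At level $-1$, every sum is $0$. A wellordered sum of ptykes is a ptyx.

Let $L$ be a linear order. We write $L\res d$ for $\{e\in L:e<d\}$, and $\infty$ for the top element of $L+1$. The order $2^L$ consists of the finite strictly decreasing sequences in $L$, compared lexicographically. The set $L^{<\omega}$ of all finite sequences carries the Kleene--Brouwer order: $s<t$ if $s^\frown\infty$ is lexicographically below $t^\frown\infty$. If $L$ is a wellorder, then $\aca$ proves that $2^L$ is a wellorder, and that a subtree of $L^{<\omega}$ is wellordered if and only if it has no path. Paths are always infinite.

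For functions $y_0,\dots,y_i\in\N^\N$, we let $\langle y_0,\dots,y_i\rangle$ be the function whose value at $m$ codes the sequence $(y_0(m),\dots,y_i(m))$.

\section{Fast-growing hierarchies of higher type}\label{SectHierarchy}
Fix $n\geq1$. In this section $X,Y,Z$ are $(n-2)$-preptykes and $A,C,E,F$ are $(n-1)$-preptykes.

The \emph{shift} $F[X]$ is the preptyx $Y\mapsto F(X+Y)$. Its symbols are the expressions $\lambda Z.e$, where $Z$ is a finite representative, $e\in F(X+Z)$, and $Z\subseteq\supp(e)$. We think of $Z$ as a set of bound variables and of $\supp(e)\cap X$ as a set of parameters. The shift is functorial in $F$ and $X$, and it preserves inclusions.

For $d\in F(X)$, let $F[X]\res d$ be the substructure of $F[X]$ whose symbols are the $\lambda Z.e$ with $e<d$ in $F(X+Z)$. Embeddings of the form $\id_X+v$ fix $d$, so
\begin{equation}\label{eqShift}
(F[X]\res d)(Y)=F(X+Y)\res d.
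\end{equation}

\begin{definition}\label{DefB}
Let $P$ be an $n$-preoperator. Then $B_P(A)$ is the least preptyx $C$ such that the following hold for every $X$.
\begin{enumerate}
\item $C(X)$ contains the term $\psi()$, and a term $a^\star$ for each $a\in A(X)$.
\item Suppose that $d=\psi(p_1,\dots,p_r)\in C(X)$ and $p\in P(C[X]\res d,X)$. If $r=0$, or if $p<p_r$ in $P(C[X],X)$, then $\psi(p_1,\dots,p_r,p)\in C(X)$.
\item The terms $a^\star$ are ordered as in $A(X)$ and precede all $\psi$-terms. The $\psi$-terms are ordered as in $2^{P(C[X],X)}$.
\item An embedding $f\colon X\to Y$ acts on the terms $a^\star$ by $A(f)$, and on the entries of $\psi$-terms by $P(C[f],f)$.
\end{enumerate}
\end{definition}

For $n=1$ we have $X=0$ and $C[X]=C$, and this is the definition in \cite[\S4]{APW}. The next proof gives the official construction.

\begin{lemma}[$\rca$]\label{LemExists}
The preptyx $B_P(A)$ exists and is primitive recursive in $P$ and $A$. Moreover, $B_P$ is an $n$-preoperator.
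\end{lemma}
\begin{proof}
We first ignore the restriction to $C[X]\res d$. Put
\[\Phi(F)(X)=A(X)+2^{P(F[X],X)},\]
and write its elements as $a^\star$ and $\psi(p_1,\dots,p_r)$. The support of a $\psi$-term consists of the $X$-components of the supports of its entries, together with the parameters of all symbols $\lambda Z.e$ in those supports. This makes $\Phi(F)$ a preptyx.

A symbol of $\Phi(F)$ is a finite expression which mentions finitely many symbols of $P$, $A$ and $F$. We code it by a number larger than all of these. Whether an expression is a symbol, and how two symbols compare, is computed from the finite substructures that they mention. Hence $\Phi$ preserves inclusions and unions of chains, and
\[R=\bigcup_m R_m,\qquad\text{where }R_0=0\text{ and }R_{m+1}=\Phi(R_m),\]
satisfies $R=\Phi(R)$. Whether $c$ is a symbol of $R$, and its comparison rules with symbols ${\leq}\,c$, are computed from the part of $R$ below $c$. So $R$ exists by primitive recursion. We call its elements \emph{raw terms}.

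We define the \emph{normal} terms by recursion on their heads. Every $a^\star$ is normal. A term $\psi(p_1,\dots,p_r)\in R(X)$ is normal if, for every $i$ and every symbol $\lambda Z.e$ in the support of $p_i$, the term $e$ is normal and
\[e<\psi(p_1,\dots,p_{i-1})\quad\text{in }R(X+Z).\]
Normality is invariant under embeddings of $X$, so the normal terms form a substructure $C\subseteq R$. It satisfies the four clauses, and each of its elements is generated by (1) and (2).

Finally, embeddings $P\to P'$ and $A\to A'$ induce an embedding $B_P(A)\to B_{P'}(A')$ by renaming symbols. A term lies in its range exactly when all symbols of $P'$ and $A'$ that occur hereditarily in the term come from $P$ and $A$. Thus $B_P(A)(X)$ is functorial, with finite supports, in $P$, $A$ and $X$.
\end{proof}

\begin{remark}
Here is the connection with \eqref{eqB}. For any finite sequence $\vec p$ in $P(C[X],X)$, let $|\vec p\,|$ be the initial segment of $C(X)$ formed by the terms $a^\star$ and the terms $\psi(\vec q\,)$ with $\vec q$ lexicographically below $\vec p$. Suppose that $d=\psi(\vec p\,)\in C(X)$ and that $\alpha$ does not exceed any entry of $\vec p$. Then
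\[|\vec p,\alpha|=|\vec p\,|\cup\{d\}\cup\bigcup\big\{|\vec p,\beta,\beta|:\beta<\alpha,\ \beta\in P(C[X]\res d,X)\big\}.\]
This is \eqref{eqB}, if one reads $|p_1,\dots,p_r|$ as $B_{p_r}\cdots B_{p_1}(A)(X)$.
\end{remark}

We shall also apply $B$ in the presence of parameters. Let $Q$ be a system with arguments $\vec X=(X_0,\dots,X_{n-1})$, where $X_l$ has level $l$, and put $X_{-1}=0$. For $1\leq k\leq n$, define
\[(B^kQ)(\vec X)=B_P(X_{k-1})(X_{k-2}),\]
where $P$ is the $k$-preoperator obtained from $Q$ by fixing all arguments except those of levels $k-1$ and $k-2$. By the last paragraph of the proof above, $B^kQ$ is again a system with arguments $\vec X$.

\section{Collapsing trees}\label{SectTrees}
We work in $\aca$ throughout this section.

\subsection{Trees for analytical formulas}
We define $k$-preptykes $G_k$, whose elements we call \emph{letters}, and we put $H_k=G_k^{<\omega}$. Let $G_0=\omega$. Let $G_{k+1}(X)$ consist of the pairs $(m,u)$, where $m\in\N$ and $u$ is an embedding of a finite substructure of $H_k$ into $X$. The support of $(m,u)$ is $\rng u$.

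Two such pairs are compared first by $m$, and then by the code of $\dom u$. If these agree, we take the numerically least symbol $h$ on which the two embeddings $u,u'$ differ, and compare $u(h)(\id)$ with $u'(h)(\id)$ in $X(\ar h)$. The \emph{numeral} of a letter $m$ or $(m,u)$ is $m$. Through $m\mapsto(m,\emptyset)$, a tree of numbers can be regarded as a substructure of any $H_k$.

\begin{lemma}[$\aca$]\label{LemLetters}
Each $G_k$ is a ptyx. All arities of $H_k$ and all finite substructures of $H_k$ are ptykes.
\end{lemma}
\begin{proof}
The case $k=0$ is clear. Assume the lemma for $k$. If $X$ is a $k$-ptyx, then each $X(\ar h)$ is a wellorder. So $G_{k+1}(X)$ is a wellordered sum of suborders of finite products of wellorders, and $G_{k+1}$ is a ptyx. A finite substructure of $H_{k+1}$ involves only sequences of bounded length, so it is a ptyx as well. An arity of $H_{k+1}$ is a finite union of copies of finite substructures of $H_k$. Its value at a ptyx is therefore a finite union of wellordered subsets of a linear order, and hence a wellorder.
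\end{proof}

A \emph{family} $S$ of level $k$ assigns to each $x\in\N^\N$ a substructure $S^x\subseteq H_k$. We require that $S^x$ contains the empty sequence and is closed under initial segments, and that its sequences of length $m$ depend only on $x\res m$. Let $S^x_j$ be the finite substructure of $S^x$ given by the symbols that are numerically less than $j$ and denote sequences of length less than $j$. It depends only on $x\res j$, and $S^x=\bigcup_jS^x_j$.

The \emph{derived family} $S'$ has level $k+1$. A sequence $((y(j),u_j))_{j<m}$ belongs to $S'^{\,x}(X)$ if $u_0\subseteq\dots\subseteq u_{m-1}$ and $\dom u_j=S_j^{\langle x,y\rangle}$ for all $j<m$. Thus we have a primitive recursive correspondence
\begin{equation}\label{eqDerived}
\big\{\text{paths through }S'^{\,x}(X)\text{ with numerals }y\big\}\longleftrightarrow\big\{\text{embeddings }S^{\langle x,y\rangle}\to X\big\}.
\end{equation}
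The following is a form of the $\Pi^1_{k+1}$-completeness of $k$-ptykes (cf.\ \cite{GR85}).

\begin{lemma}[$\aca$]\label{LemNF}
Let $\theta(x,y)$ be $\Pi^1_k$, or $\Pi^0_1$ if $k=0$. There is a family $S$ of level $k$ such that $\theta(x,y)$ holds if and only if, for some $(k-1)$-ptyx $X$, there is a path through $S^x(X)$ with numerals $y$. In particular, $S^x$ is a ptyx if and only if $\neg\exists y\,\theta(x,y)$.
\end{lemma}
\begin{proof}
For $k=0$ this is the representation of closed sets by trees. The last assertion always follows from the first, since $G_k$ is a ptyx.

Let $\theta$ be $\Pi^1_{k+1}$. Write it as $\neg\exists v\,\theta'(\langle x,y\rangle,v)$ with $\theta'$ as in the case of $k$, using Kleene's normal form if $k=0$. Let $S$ be the family for $\theta'$. Then $\theta(x,y)$ holds if and only if $S^{\langle x,y\rangle}$ is a ptyx, that is, if and only if it embeds into a ptyx. By \eqref{eqDerived}, the family $S'$ is as required.
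\end{proof}

\subsection{The collapsing lemma}
Fix $n$, and consider systems with arguments $\vec X=(X_0,\dots,X_{n-1})$. By Lemma \ref{LemLetters}, the system
\[G(\vec X)=G_0+G_1(X_0)+\dots+G_n(X_{n-1})\]
is wellfounded. A \emph{tree} is a substructure $T\subseteq G^{<\omega}$ that is closed under initial segments. A \emph{ranking} of $T$ in a system $Q$ is a family of maps $\rho\colon T(\vec X)\to Q(\vec X)$ which commutes with embeddings and satisfies $\rho(s')<\rho(s)$ whenever $s'$ properly extends $s$. It is coded by its values on the symbols of $T$. For $1\leq k\leq n$, put
\[\Gamma_kQ=B^k\big(Q\times(G+1)\big).\]

Let $\pi\colon\N^2\to\N$ be Cantor's pairing bijection, which is strictly increasing in each argument. The $i$th \emph{column} of a finite or infinite sequence $s$ of letters is $s(\pi(i,0)),s(\pi(i,1)),\dots$, as far as it is defined. For $i\geq1$, the first entry of the column is its \emph{flag} and the remaining entries form its \emph{body}. Let $y_0$ be the sequence of numerals of column $0$. For $i\geq1$, let $y_i$ be the sequence of numerals of the body of column $i$, and put
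\[z_i=\langle y_0,\dots,y_{i-1}\rangle.\]
If the body of column $i$ has length $m$, then $s$ determines $z_i\res m$, by the monotonicity of $\pi$. So the following definition makes sense.

\begin{definition}\label{DefPlus}
Let $T$ be a tree, let $1\leq k\leq n$, and let $S$ be a family of level $k-1$. The \emph{extension of $T$ by $S$} is the tree $T^+$ defined as follows. A sequence belongs to $T^+(\vec X)$ if its column $0$ belongs to $T(\vec X)$ and each nonempty column $i\geq1$ is of one of two kinds:
\begin{enumerate}
\item its flag is $0\in G_0$, and its body belongs to $S^{z_i}(X_{k-2})$;
\item its flag is $1\in G_0$, and its body is a sequence of letters $(0,u_j)\in G_k(X_{k-1})$ with $u_0\subseteq u_1\subseteq\cdots$ and $\dom u_j=S^{z_i}_j$.
\end{enumerate}
\end{definition}

A path through $T^+(\vec X)$ thus answers infinitely many questions, each depending on the earlier answers. Column $i$ supplies either a path through $S^{z_i}(X_{k-2})$ or an embedding of $S^{z_i}$ into $X_{k-1}$.

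The next lemma is the heart of the paper. Its idea is that the embedding owed by a column with flag $1$ can be manufactured by collapsing. Each node $w$ of $S^{z_i}$ gives an alternative sequence, in which column $i$ has flag $0$ and body $w$. All these alternatives lie to the left of the given sequence, so their collapses are available as parameters.

\begin{lemma}[$\aca$]\label{LemCollapse}
Let $T^+$ be as in Definition \ref{DefPlus}. If $T^+$ has a ranking in $Q$, then $T$ has a ranking in $\Gamma_kQ$.
\end{lemma}
\begin{proof}
Call a column \emph{blank} if it is an initial segment of $1,0,0,\dots$, with letters from $G_0$. Define $T^-$ like $T^+$, except that columns with flag $1$ must be blank.

Let $\rho$ be the given ranking. Fix and suppress the arguments of levels other than $k-1$ and $k-2$. Let $P$ be the $k$-preoperator obtained in this way from $Q\times(G+1)$. Fix a $(k-1)$-preptyx $A$, and let $R$ be the preptyx of raw terms for $P$ and $A$. The $(k-2)$-preptyx $X$ will vary. The maps
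\[A(Y)\to A(X+Y)\to R(X+Y),\]
of which the second is $a\mapsto a^\star$, form an embedding $\iota\colon A\to R[X]$ that is natural in $X$. It sends each letter $g\in G(A,X)$ to a letter $\iota g\in G(R[X],X)$. We put $\iota\infty=\infty$.

By recursion on $m$, simultaneously for all $X$, we associate to each $s\in T^-(A,X)$ of length $m$ a sequence $s^+\in T^+(R[X],X)$ of length $m$ and a raw term $e(s)\in R(X)$. They will have the following properties.
\begin{enumerate}
\item[(a)] Both commute with embeddings of $X$, and $(s\res r)^+=s^+\res r$.
\item[(b)] The term $e(s)$ has the same support in $X$ as $s$.
\item[(c)] The map $e$ is strictly increasing for the Kleene--Brouwer order.
\item[(d)] The term $e(s)$ is normal.
\end{enumerate}
By (a), it suffices to treat finite $X$, and each value will be computed from finitely many earlier ones. So the recursion and the accompanying induction are available in $\aca$.

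\emph{Definition of $s^+$.} Suppose that column $i\geq1$ of $s$ has flag $1$, and that $\pi(i,j+1)<m$. For $w\in S^{z_i}_j(Y)$, let $s_{i,w}$ be the sequence of length $\pi(i,|w|+1)$ such that:
\begin{itemize}
\item the columns before $i$ are initial segments of those of $s$;
\item column $i$ has flag $0$ and body $w$;
\item the columns after $i$ are blank.
\end{itemize}
Here the letters of $s$ and $w$ are moved along the inclusions of $X$ and $Y$ into $X+Y$. Then $s_{i,w}\in T^-(A,X+Y)$, and its length is less than $m$.

The map $w\mapsto s_{i,w}$ is natural in $Y$ and preserves supports in $Y$. It also preserves the Kleene--Brouwer order. Indeed, if $w'$ properly extends $w$, then $s_{i,w'}$ properly extends $s_{i,w}$. If $w$ and $w'$ first differ at $l$, then $s_{i,w}$ and $s_{i,w'}$ first differ at $\pi(i,l+1)$, where they have the entries $w(l)$ and $w'(l)$. By the induction hypotheses (a)--(c), the maps $w\mapsto e(s_{i,w})\in R(X+Y)$ therefore form an embedding
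\[u_{i,j}\colon S^{z_i}_j\to R[X].\]
These embeddings increase with $j$, and $u_{i,j}$ depends only on $s\res\pi(i,j+1)$.

Obtain $s^+$ from $\iota s$ by putting the letter $(0,u_{i,j})$ at position $\pi(i,j+1)$, for all such $i$ and $j$. No numeral changes, so $s^+\in T^+(R[X],X)$.

\emph{Definition of $e(s)$.} Put $s(m)=\infty$, and let
\[q_r=\big(\rho(s^+\res r),\,\iota s(r)\big)\in P(R[X],X)\qquad\text{for }r\leq m.\]
As $\rho$ is a ranking, $q_0>\dots>q_m$. We may thus set
\[e(s)=\psi(q_0,\dots,q_m).\]

\emph{Verification.} Property (a) follows from the construction, the induction hypothesis, and the naturality of $\rho$ and $\iota$. By naturality, the support of $e(s)$ is contained in that of $s$. The reverse inclusion holds because every letter of $s$ occurs in some $q_r$. This gives (b).

For (c), let $s<t$, and let $r$ be the first position where $s^\frown\infty$ and $t^\frown\infty$ differ. By (a), the terms $e(s)$ and $e(t)$ have the same entries before $r$, and their entries at $r$ have the same first component. The second component is smaller in $e(s)$. Hence $e(s)<e(t)$.

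For (d), consider a symbol of $R[X]$ in the support of $q_r$. It occurs in $s^+\res r$ or in $\iota s(r)$. If it lies in the range of $\iota$, then it has the form $\lambda Z.a^\star$, and $a^\star$ is normal and below every $\psi$-term. Otherwise it has the form $\lambda Z.e(s_{i,w})$, where the position $c=\pi(i,0)$ of the flag satisfies $c<r$. The term $e(s_{i,w})$ is normal by the induction hypothesis. All positions before $c$ belong to columns before $i$, so $s_{i,w}$ and $s$ agree there. At $c$ their entries are $0$ and $1$, respectively. By (a), $e(s_{i,w})$ begins with $q_0,\dots,q_{c-1},q'$ for some $q'<q_c$. Thus
\[e(s_{i,w})<\psi(q_0,\dots,q_c)\leq\psi(q_0,\dots,q_{r-1})\quad\text{in }R(X+Z),\]
as normality requires. This completes the recursion.

Given $t\in T(A,X)$, let $t^-\in T^-(A,X)$ be the sequence of length $\pi(0,|t|)$ whose column $0$ is $t$ and whose other columns are blank. By (d), we have $e(t^-)\in B_P(A)(X)=(\Gamma_kQ)(\vec X)$. If $t'$ properly extends $t$, then $t'^-$ properly extends $t^-$, and (c) gives $e(t'^-)<e(t^-)$. Every step of the recursion also commutes with embeddings of $A$ and of the suppressed arguments, since $\rho$ and $\iota$ do. Hence $t\mapsto e(t^-)$ is a ranking of $T$ in $\Gamma_kQ$.
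\end{proof}

\section{Proof of the theorem}\label{SectTheorem}
We now prove Theorem \ref{MainIntro}. Fix $n\geq1$. We begin by deriving the wellordering principles from strong dependent choice.

\begin{lemma}[strong $\Sigma^1_n$-$\dc$]\label{LemSaturate}
Let $C$ be an $(n-1)$-preptyx and $X$ an $(n-2)$-ptyx. Then $X$ embeds into an $(n-2)$-ptyx $\Omega$ with the following property: if $d\in C(\Omega)$ and $C(\Omega)\res d$ is wellordered, then $C[\Omega]\res d$ is a ptyx.
\end{lemma}
\begin{proof}
For $n=1$, take $\Omega=0$. Otherwise, let $M$ be a countable coded $\beta_n$-model that contains $C$ and $X$. Being an $(n-2)$-ptyx is absolute for $M$. So we can list the $(n-2)$-ptykes in $M$ as $Y_0,Y_1,\dots$, with each of them occurring infinitely often. Put
\[\Omega=\sum_{i\in\N}Y_i\qquad\text{and}\qquad\Omega_m=\sum_{i<m}Y_i.\]
Then $\Omega$ is a ptyx, and each $\Omega_m$ belongs to $M$.

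Suppose that $d\in C(\Omega)$ and that $C[\Omega]\res d$ is not a ptyx. By \eqref{eqShift}, $C(\Omega+Y)\res d$ is illfounded for some ptyx $Y$. Choose $m$ with $d\in C(\Omega_m)$. The ptyx $Y'=\sum_{i\geq m}Y_i+Y$ witnesses the statement
\[\text{``there is a ptyx $Y'$ such that $C(\Omega_m+Y')\res d$ is illfounded.''}\]
This statement is $\Sigma^1_n$ with parameters in $M$, so it is witnessed by some $Y_i$ with $i\geq m$. As $\Omega_m+Y_i$ embeds into $\Omega$ over $\Omega_m$, the order $C(\Omega)\res d$ is illfounded.
\end{proof}

\begin{lemma}[strong $\Sigma^1_n$-$\dc$]\label{LemWF}
If $P$ is an $n$-operator, then so is $B_P$.
\end{lemma}
\begin{proof}
Let $A$ and $X$ be ptykes, let $C=B_P(A)$, and take $\Omega$ from Lemma \ref{LemSaturate}. It suffices to show that $C(\Omega)$ is wellordered. By $\Pi^1_1$-comprehension, we can form
\[W=\{d\in C(\Omega):C(\Omega)\res d\text{ is wellordered}\}.\]
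This is a wellordered initial segment. It contains $\psi()$ and all terms $a^\star$, because $A(\Omega)$ is a wellorder. Put
\[E=\bigcup_{d\in W}C[\Omega]\res d.\]
For every ptyx $Y$, the order $E(Y)$ is a union of wellordered initial segments of $C(\Omega+Y)$, by the choice of $\Omega$. So $E$ is a ptyx, and $P(E,\Omega)$ is a wellordered suborder of $P(C[\Omega],\Omega)$. Let $U$ be the set of $\psi$-terms in $C(\Omega)$ whose entries all lie in $P(E,\Omega)$. It embeds into $2^{P(E,\Omega)}$, so it is wellordered.

Suppose that $\psi(p_1,\dots,p_r)\in C(\Omega)\setminus W$. Take the least $i$ with $\psi(p_1,\dots,p_i)\notin W$. For each $l\leq i$, the term $d=\psi(p_1,\dots,p_{l-1})$ lies in $W$, and so
\[p_l\in P(C[\Omega]\res d,\Omega)\subseteq P(E,\Omega).\]
Thus $\psi(p_1,\dots,p_i)\in U\setminus W$. We have shown that every element outside $W$ is greater than or equal to an element of $U\setminus W$. If there were such elements, the least element $d$ of $U\setminus W$ would satisfy $C(\Omega)\res d=W$. This would give $d\in W$, a contradiction. Hence $C(\Omega)=W$.
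\end{proof}

\begin{lemma}[strong $\Sigma^1_n$-$\dc$]\label{LemFinite}
If $P$ is a weakly finite $n$-operator, then so is $B_P$.
\end{lemma}
\begin{proof}
Let $A$ be a weakly finite ptyx and $X$ a finite ptyx. By Lemma \ref{LemWF}, $C=B_P(A)$ is a ptyx. We must show that $C(X)$ is finite. Using comprehension, list the finite $(n-2)$-ptykes as $Y_0=X,Y_1,\dots$, each infinitely often. Put $\Omega=\sum_iY_i$ and $\Omega_m=\sum_{i<m}Y_i$. Call $d\in C(\Omega)$ \emph{small} if $C(\Omega_m)\res d$ is finite for every $m$ with $d\in C(\Omega_m)$.

We claim that an initial segment $J$ of $C(\Omega_m)$ is finite if all its elements are small. Let $d\in J$. For each finite ptyx $Z$, the sum $\Omega_m+Z$ embeds over $\Omega_m$ into some $\Omega_l$. So the ptyx $C[\Omega_m]\res d$ is weakly finite, by \eqref{eqShift}, and hence $P(C[\Omega_m]\res d,\Omega_m)$ is finite. It follows that the sequences $\vec p$ with $\psi(\vec p\,)\in J$ form a finitely branching tree. A path through it would descend in the wellorder $P(C[\Omega_m],\Omega_m)$. By K\"onig's lemma the tree is finite. Since $A(\Omega_m)$ is finite too, the claim follows.

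By the claim and induction along the wellorder $C(\Omega)$, every element is small. Applying the claim to $J=C(\Omega_1)$ shows that $C(X)$ is finite.
\end{proof}

We turn to the reversal. Call an $n$-preoperator $P$ \emph{tame} if, for each of its arities $(E,X)$, all arities of $E$ are ptykes.

\begin{lemma}[$\aca$]\label{LemReversal}
Suppose that $B_P(0)(0)$ is a wellorder for every tame $n$-operator $P$. Then strong $\Sigma^1_n$-$\dc$ holds.
\end{lemma}
\begin{proof}
Let $\eta$ be as in \eqref{eqDC}. Write $\eta(i,U,Y)$ as $\exists v\,\eta_0(i,U,Y,v)$, where $\eta_0$ is $\Pi^1_{n-1}$, or $\Pi^0_1$ if $n=1$. Regard each $y\in\N^\N$ as a code for a set $Y_y$ and a function $v_y$. Let $\theta(\langle y_0,\dots,y_i\rangle,y)$ say that $\eta_0(i,U,Y_y,v_y)$ holds, where $U$ is the join of $Y_{y_1},\dots,Y_{y_i}$. Let $S$ be the family of level $n-1$ which Lemma \ref{LemNF} gives for $\theta$. Let $T$ be the tree of finite sequences of zeros, and let $T^+$ be its extension by $S$.

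Suppose first that $T^+(\vec X)$ has a path for some tuple $\vec X$ of ptykes. If column $i\geq1$ has flag $0$, then $\theta(z_i,y_i)$ holds. If it has flag $1$, then $S^{z_i}$ embeds into the ptyx $X_{n-1}$, so $\theta(z_i,y)$ fails for all $y$. Hence the set $Z$ with $(Z)_i=Y_{y_{i+1}}$ satisfies \eqref{eqDC}.

Suppose now that there is no such path. Then $T^+$, with its Kleene--Brouwer order, is a wellfounded system $Q$. The identity is a ranking of $T^+$ in $Q$. Let $P$ be obtained from $Q\times(G+1)$ by setting all arguments of level below $n-2$ equal to $0$. Then $P$ is an $n$-operator. Every symbol of $X_{n-1}$ in the support of a letter has the same arity as a symbol of $H_{n-1}$, so $P$ is tame by Lemma \ref{LemLetters}. Lemma \ref{LemCollapse} gives a ranking of $T$ in $\Gamma_nQ$. Since $T(0,\dots,0)$ has a path, the order $(\Gamma_nQ)(0,\dots,0)=B_P(0)(0)$ is illfounded. This contradicts the hypothesis.
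\end{proof}

\begin{lemma}[$\aca$]\label{LemPadding}
For each tame $n$-operator $P$, there is a weakly finite $n$-operator $\hat P$ such that $B_P(0)$ embeds into $B_{\hat P}(\omega)$.
\end{lemma}
\begin{proof}
Write $\#p\in\N$ for the head of $p\in P(E,X)$. Let $\hat P(E,X)$ consist of the pairs $(p,v)$, where $p\in P(E,X)$ and $v$ is a strictly increasing sequence of length $\#p$ in $E(0)$. Order these pairs lexicographically. Clearly $\hat P$ is an operator.

Let $E$ be a weakly finite ptyx and $X$ a finite ptyx. As $E(0)$ is finite, only finitely many heads $\#p$ occur in $\hat P(E,X)$. Moreover, $E$ has only finitely many symbols whose arity is a given finite ptyx. By tameness, each arity of $P$ therefore has only finitely many embeddings into $(E,X)$. So $\hat P(E,X)$ is finite.

Let $R=\bigcup_mR_m$ be the raw terms for $P$ and $0$, and let $\hat R$ be those for $\hat P$ and $\omega$. We define an increasing chain of embeddings $j_m\colon R_m\to\hat R$. The first is empty, and $j_{m+1}$ replaces each entry $p$ of a $\psi$-term over $X$ by
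\[\big(P(j_m[X],\id_X)(p),\ (0^\star,1^\star,\dots,(\#p-1)^\star)\big).\]
This replacement is strictly increasing and natural in $X$, and it preserves supports in $X$. So $j_{m+1}$ is an embedding. The added terms $l^\star$ are normal and lie below all $\psi$-terms. By induction on $m$, it follows that normal terms are sent to normal terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainIntro}]
By Lemmata \ref{LemWF} and \ref{LemFinite}, (1) implies (2) and (3). Clearly (3) implies (4).

Each of (2) and (4) implies $\aca$ over $\rca$. By the theorem of Girard and Hirst \cite{Hi94}, it is enough to show that $2^L$ is a wellorder whenever $L$ is. Under (4), take the constant operator $P=L$, for which $B_P(0)(0)\cong2^L$. Under (2), take the weakly finite operator $P(E,X)=E(0)$. Then $B_P(L)(0)$ contains the copy of $2^L$ formed by the terms $\psi(a_1^\star,\dots,a_r^\star)$ with $a_1>\dots>a_r$.

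Now (4) implies (1) by Lemma \ref{LemReversal}, and (2) implies (1) by Lemmata \ref{LemPadding} and \ref{LemReversal}.
\end{proof}

Corollary \ref{CorIntro} follows by Theorem \ref{ThmSimpson}.

\section{The proof-theoretic ordinals}\label{SectOrdinals}
The \emph{proof-theoretic ordinal} of a theory is the supremum of the order types of the primitive recursive linear orders that it proves to be wellorders. Fix $n\geq1$. All systems below have arguments $\vec X=(X_0,\dots,X_{n-1})$.

\begin{definition}
Let $I(\vec X)=X_0+X_1(X_0)+\dots+X_{n-1}(X_{n-2})$, and put
\[\Theta^n_0=(\omega\times I+1)\times\varepsilon_0,\qquad\Theta^n_{j+1}=\Gamma_n\cdots\Gamma_2\Gamma_1\Theta^n_j.\]
\end{definition}

By Lemma \ref{LemExists}, these systems are primitive recursive. By Lemma \ref{LemWF}, strong $\Sigma^1_n$-$\dc$ proves that each $\Gamma_k$ with $k\leq n$ preserves wellfoundedness of systems. It also proves that $\Theta^n_0$ is wellfounded. By the conservation result in Theorem \ref{ThmSimpson}, $\Pi^1_n$-$\ca$ therefore proves that $\Theta^n_j(0,\dots,0)$ is a wellorder, for each $j$. This is one half of Theorem \ref{OrdIntro}.

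For the other half, let $\prec$ be a primitive recursive linear order which $\Pi^1_n$-$\ca$ proves to be a wellorder. Let $T_0$ be the tree of $\prec$-descending sequences of numbers. We shall extend $T_0$ repeatedly, until a path through the extension would describe enough of a model of $\Pi^1_n$-$\ca$ to give a contradiction. We then use Lemma \ref{LemCollapse} to return to $T_0$.

By Kleene's normal form, there is a primitive recursive family $S_0$ of level $0$ with the following property. Let $\varphi_1(z)$ say that $S_0^z$ has a path, and let
\[\varphi_{k+1}(z)\equiv\exists y\,\neg\varphi_k(\langle z,y\rangle).\]
Then $\Pi^1_n$-$\ca$ is axiomatized over $\aca$ by the statement that $\{b:\varphi_n(b^\frown z)\}$ exists for every $z$. Put $S_{k+1}=S_k'$; in this section the subscript of $S$ indicates the level.

For $1\leq k\leq n$, define a primitive recursive family $D_k$ of level $k-1$. At $z=\langle y_0,\dots,y_{i-1}\rangle$ it is given as follows.
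\begin{enumerate}
\item If $i=2a+1$, then $D_k^z$ is a tree of numbers. It contains a sequence $\sigma$ of length $m$ if each $\sigma(l)$ codes a halting computation of the $a$th oracle machine on input $l$, whose oracle answers are consistent with $y_0\res m$. Its paths are thus the sequences of computations of the function $\{a\}^{y_0}$.
\item If $i=2a+2$, then $D_k^z=S_{k-1}^v$, where $v(l)$ is the output recorded in $y_{2a+1}(l)$.
\end{enumerate}
Let $T_{r+1}$ be the extension of $T_r$ by $D_{k}$, where $k=k_r=n-(r\bmod n)$.

Let $\mathcal U$ be primitive recursive arithmetic, formulated as a universal theory and relativized to function symbols for $\vec X$ and $f_0,f_1,\dots$. It has additional universal axioms saying that $\vec X$ is a tuple of preptykes, that $f_r$ is a path through $T_r(\vec X)$, and that $f_r$ is column $0$ of $f_{r+1}$. In a model of $\mathcal U$, call a function \emph{explicit} if it has the form $m\mapsto t(a,m)$ for a term $t$ and an element $a$.

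\begin{lemma}\label{LemModel}
In every model $M$ of $\mathcal U$, there is an explicit descending sequence in $I(\vec X)$.
\end{lemma}
\begin{proof}
Suppose not. Let $x_r$ be the sequence of numerals of $f_r$. It is primitive recursive in $x_{r+1}$. Let $N$ consist of the explicit functions that are primitive recursive in some $x_r$, with a parameter from $M$. We regard $N$ as a second-order structure over $M$. It is closed under primitive recursion and satisfies quantifier-free induction. We show that it is a model of $\Pi^1_n$-$\ca$. This is a contradiction, since $x_0\in N$ is $\prec$-descending.

First we observe:
\begin{itemize}
\item[$(*)$] If $\{a\}^{x_r}$ is total and its sequence of computations belongs to $N$, then column $2a+1$ of $f_{r+1}$ has flag $0$.
\end{itemize}
Otherwise, the body of that column gives an explicit embedding of the tree of computations into $X_{k-1}$, where $k=k_r$. This embedding sends the given path to an explicit descending sequence in $X_{k-1}(X_{k-2})$, and hence in $I(\vec X)$.

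Let $g\in N$ be primitive recursive in $x_r$. Let $a(b)$ be an index, primitive recursive in $b$, of the machine that searches for an $m$ with $g(m)=b$, whatever its input. If $b\in\rng g$, then column $2a(b)+1$ of $f_{r+1}$ has flag $0$, by $(*)$. Conversely, if the flag is $0$, then the body contains a halting computation, so $b\in\rng g$. Thus $\rng g$ belongs to $N$. It follows that $N\models\aca$.

Let $z\in N$ and $1\leq k\leq n$. Call $z$ \emph{$k$-positive} if there is an explicit path through $S_{k-1}^z(X_{k-2})$ whose sequence of numerals belongs to $N$. Call it \emph{$k$-negative} if there is an explicit embedding of $S_{k-1}^z$ into $X_{k-1}$. It cannot be both, as that would give an explicit descending sequence in $X_{k-1}(X_{k-2})$.

To see that it is one of the two, choose $r$ with $k_r=k$ such that $z$ is primitive recursive in $x_r$. Then $z=\{a\}^{x_r}$ for some $a\in M$ whose sequence of computations is in $N$. By $(*)$, column $2a+2$ of $f_{r+1}$ concerns the tree $S_{k-1}^z$. So $z$ is $k$-positive if the flag of that column is $0$, and $k$-negative if it is $1$.

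We claim that $z$ is $k$-positive if and only if $N\models\varphi_k(z)$. For $k=1$ this holds by definition. By \eqref{eqDerived}, $z$ is $(k+1)$-positive if and only if $\langle z,y\rangle$ is $k$-negative for some $y\in N$. By the preceding dichotomy and the induction hypothesis, this means that $N\models\exists y\,\neg\varphi_k(\langle z,y\rangle)$, as required.

Finally, given $z\in N$, choose $r$ with $k_r=n$ such that $z$ is primitive recursive in $x_r$. Choose indices $a(b)$ for $b^\frown z$ as above, primitive recursively in $b$. Then $N\models\varphi_n(b^\frown z)$ if and only if column $2a(b)+2$ of $f_{r+1}$ has flag $0$. So the set of these $b$ belongs to $N$.
\end{proof}

The next proof uses two classical results. The first is the following form of Herbrand's theorem \cite{KPT}. If a universal theory proves $\exists a\,\forall m\,\delta(a,m)$, with $\delta$ quantifier-free, then there are terms $a_1,\dots,a_c$ such that it proves
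\begin{equation}\label{eqKPT}
\delta(a_1,m_1)\vee\delta(a_2(m_1),m_2)\vee\dots\vee\delta(a_c(m_1,\dots,m_{c-1}),m_c).
\end{equation}
The second is Gentzen's bound \cite{Ge43}: a primitive recursive relation that is provably wellfounded in $\aca$ has rank below $\varepsilon_0$.

\begin{lemma}\label{LemBase}
For some $j$, the tree $T_{jn}$ has a ranking in $\Theta^n_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemModel} and compactness, finitely many terms suffice for all models of $\mathcal U$. We merge them into a single term $t$ by a case distinction on the parameter. Then $\mathcal U$ proves $\exists a\,\forall m\,\delta(a,m)$, where $\delta(a,m)$ says that $t(a,m+1)<t(a,m)$ are elements of $I(\vec X)$. So $\mathcal U$ proves a disjunction \eqref{eqKPT}. Choose $j$ such that the proof mentions no $f_r$ with $r>jn$. The paths $f_r$ with $r<jn$ can be read off from $f=f_{jn}$.

Consider the following algorithm with oracle $(\vec X,f)$. It makes at most $c$ attempts. In attempt $l$, it computes $a=a_l(m_1,\dots,m_{l-1})$ and tests $\delta(a,m)$ for $m=0,1,\dots$. After each successful test it outputs $(c-l,t(a,m))$. At the first unsuccessful test it sets $m_l=m$ and begins the next attempt. The outputs strictly descend in $\omega\times I(\vec X)$. By \eqref{eqKPT}, $\aca$ proves that there are infinitely many outputs whenever $f$ is a path through $T_{jn}(\vec X)$.

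We must make the outputs independent of the way $\vec X$ is coded. The head of a node $s$ of $T_{jn}$ determines the heads of its initial segments and the embeddings between their arities. So the heads form a primitive recursive tree. A branch through this tree determines, primitive recursively, a tuple $\vec Y$, namely the direct limit of the arities, together with a path $f$ through $T_{jn}(\vec Y)$. The part of $\vec Y$ built from the initial segments of $s$ is canonically isomorphic to $\supp(s)$.

For $s\in T_{jn}(\vec X)$, run the algorithm for $|s|$ steps on the part of $(\vec Y,f)$ determined by the head of $s$. Stop earlier if it needs information beyond that part, or is about to output an element outside it. Through the canonical isomorphism, this yields a finite descending sequence
\[\out(s)\quad\text{in}\quad\omega\times I(\supp(s))\subseteq\omega\times I(\vec X).\]
The map $\out$ commutes with embeddings, and $\out(s')$ extends $\out(s)$ whenever $s'$ extends $s$. The length of $\out(s)$ depends only on the head of $s$. Provably in $\aca$, this length is unbounded along every branch of the tree of heads.

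Write $h'\sqsubset h$ if the head $h'$ properly extends $h$ and gives the same length of output. This relation is primitive recursive and provably wellfounded in $\aca$. So it has a rank function $o$ with values below $\varepsilon_0$. Let $\ell(s)$ be the last entry of $\out(s)$, or $\infty$ if there is none. For a node $s$ with head $h$, put
\[\rho(s)=(\ell(s),o(h))\in\Theta^n_0(\vec X).\]
When $s$ is properly extended, either $\ell$ decreases, or $\ell$ is unchanged and $o$ decreases. So $\rho$ is a ranking.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OrdIntro}]
Take $j$ from Lemma \ref{LemBase}. Apply Lemma \ref{LemCollapse} to pass from $T_{r+1}$ to $T_r$, for $r=jn-1,\dots,0$. The levels $k_r$ run $j$ times through $1,\dots,n$. Hence $T_0$ has a ranking in $\Theta^n_j$. The root of the tree of $\prec$-descending sequences has rank equal to the order type of $\prec$. This order type is therefore at most that of $\Theta^n_j(0,\dots,0)$. The opposite bound was proved at the start of this section. The statement about full second-order arithmetic follows, as that theory is the union of the theories $\Pi^1_n$-$\ca$.
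\end{proof}

\begin{remark}
Theorem \ref{OrdIntro} identifies the ordinals. We have not given a cut elimination procedure, nor a direct translation between the orders $\Theta^n_j(0,\dots,0)$ and the notation systems of \cite{Ar,Ra95}.
\end{remark}

\end{document}
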